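\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\operatorname{div}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}
\title[Failure of the three-balls inequality]{Failure of the three-balls inequality for differences of $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cauchy problem for the $p$-Laplace equation is not H\"older stable, with any exponent, when $n\ge3$ and $1<p\le 7/5$. For every $M$ there are two uniformly bounded $p$-harmonic functions which differ by $\delta$ at the center of a ball and by at most $\delta^M$ outside an arbitrarily thin slab. Both are real analytic and have no critical points. The proof uses the critical lines of a periodic solution as perfect conductors.
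\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the statement of the main result}

This paper is about quantitative unique continuation for the $p$-Laplace equation
\begin{equation}\label{e0}
\Delta_pu=\D(|\nabla u|^{p-2}\nabla u)=0
\end{equation}
in the singular range $1<p<2$. Given radii $0<r_1<r_2<r_3$, we ask whether there are $C,\theta>0$ such that
\begin{equation}\label{tb}
\sup_{B_{r_2}}|u-v|\le C\Big(\sup_{B_{r_1}}|u-v|\Big)^{\theta}
\end{equation}
for all solutions $u,v$ with $|u|,|v|\le1$ in $B_{r_3}$. For linear elliptic equations with Lipschitz coefficients, \eqref{tb} follows from the three-balls inequality. It is a standard product of Carleman estimates and of the frequency method of Garofalo and Lin \cite{GL}, and it is the basic estimate behind the H\"older stability of the Cauchy problem, see \cite{ARRV}.

For a nonlinear equation one tries to reduce to the linear theory. A power below $2$ defeats this reduction, because the linearization has very singular coefficients. In the sublinear equation $-\Delta v=|v|^{q-2}v$, $1\le q<2$, the singular coefficient is the potential $|v|^{q-2}$. Soave and Weth \cite{SW} and R\"uland \cite{Ru} nevertheless proved unique continuation from the zero solution. Banerjee and Manna \cite{BM} obtained the space-like parabolic version, and Arya and Banerjee \cite{AB} proved strong backward uniqueness, by Carleman estimates and a monotonicity formula fitted to the nonlinearity. It is natural to ask how far such methods reach when the singular power moves into the principal part, as in \eqref{e0}, and when two arbitrary solutions are compared.

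In the plane, unique continuation for \eqref{e0} is classical \cite{Al,BI,Mf}. Quantitative estimates there are due to Guo and Kar \cite{GK}, and Mercuri \cite{Mer} has recently treated lower order terms and axially symmetric solutions. For $n\ge3$ the problem is open, both for one solution and for the difference of two, see \cite{Li,Mer}. Granlund and Marola \cite{GM} reduced the case of one solution to the boundedness of a frequency function. The counterexamples of Martio \cite{Mar} concern equations with variable coefficients. We show that for \eqref{e0} itself the quantitative form \eqref{tb} of the principle is false.

\begin{thrm}\label{main}
Let $n\ge3$, $1<p\le 7/5$, $d\in\mathbb N$, $M>1$ and $0<\eta<1$. For every sufficiently small $\delta>0$ there are $p$-harmonic functions $u,v$ in $B_2\subset\R^n$, real analytic and without critical points, such that
\[
\|u\|_{C^d(B_2)}\le1,\qquad \|v\|_{C^d(B_2)}\le 1,
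\]
\[
|u(0)-v(0)|\ge\delta,\qquad \|u-v\|_{C^d(B_2\cap\{|X_1|\ge\eta\})}\le\delta^M .
\]
\end{thrm}

\begin{cor}\label{cor}
Let $n\ge3$ and $1<p\le7/5$.

i) There are no radii $0<r_1<r_2<r_3$ and constants $C,\theta>0$ for which \eqref{tb} holds.

ii) The Cauchy data of a $p$-harmonic function on $\partial B_1\cap\{|X_1|\ge\eta\}$ do not determine its value at the origin with H\"older stability, however small $\eta$ is.

Both statements remain true under an a priori bound in any fixed $C^d$ norm.
\end{cor}

Three remarks are in order.

\begin{rmrk}
As far as we know, this is the first failure of a three-balls inequality for the unperturbed equation \eqref{e0}. It excludes every Carleman estimate or monotonicity formula that would imply \eqref{tb}. Since our examples are stationary solutions of $u_t=\Delta_pu$, it also excludes the corresponding space-like estimate for that equation. The theorem does not decide the qualitative unique continuation problem, nor \eqref{tb} in the special case $v=0$.
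\end{rmrk}

\begin{rmrk}
The mechanism is as follows. We start from a solution $U=e^{\lambda t}f(x)$ in $\R^2\times\R$, with $f$ doubly periodic, whose critical set is a lattice of parallel lines. At distance $r$ from such a line, the linearized equation has conductivity of order $r^{-a}$ with $a>2$. This is not integrable, so each line is a perfect conductor and can be held at a potential of our choice. Across the lattice, only finitely many Floquet modes decay more slowly than a given rate. With enough lines they can all be cancelled. The main work is to do this for the nonlinear equation to arbitrary order, although the perturbation destroys the critical lines.
\end{rmrk}

\begin{rmrk}
The restriction on $p$ is used only to have $a>2$ for the triangular lattice, see \eqref{exp}. We do not know what happens for larger $p$.
\end{rmrk}

Several of our tools are classical. The planar solutions come from the hodograph method, as in Krol' \cite{Kr} and Aronsson \cite{Ar}, and separable solutions in cones go back to Tolksdorf \cite{To}. The role of the integrability of $|\nabla u|^{p-2}$ in the linearized theory was brought out by Damascelli and Sciunzi \cite{DS}. Thin highly conducting fibers are familiar in homogenization \cite{BB}, and the link between flat spectral bands and fast decay is explained in \cite{Ku}. Matched asymptotics are organized as in \cite{Me,Gr}. Counting arguments were used to prove instability in inverse problems by Mandache \cite{Man}. For unique continuation results for other nonlinear equations we refer to \cite{AS,BG}.

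Section \ref{s:n} collects the model solutions and the expansions that we use, and states the existence of approximate solutions. In Section \ref{s:main} we construct these and then correct them to exact solutions.

\section{Notations and Preliminaries}\label{s:n}

It suffices to treat $n=3$, since one can add dummy variables. We write points of $\R^3$ as $(x,t)$ with $x=(x_1,x_2)$. Here $t$ is a space variable, and $\nabla$, $\D$ act on all the variables on which a function depends. The horizontal and vertical parts of a vector field $\mathbf G$ are $\mathbf G^x$ and $\mathbf G^t$. We put $F(q)=|q|^{p-2}q$.

We use freely the comparison principle, Harnack's inequality, Hopf's lemma, odd reflection, interior $C^{1,\alpha}$ estimates, and analyticity away from critical points, see \cite{HKM,Le,Li,To}. We also need the boundary Harnack principle of Lewis and Nystr\"om \cite{LN}.

\begin{lemma}\label{ln}
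Let $u_1,u_2$ be positive and $p$-harmonic in a bounded Lipschitz domain, and suppose that they vanish continuously on the boundary near a boundary point. Then $\log(u_1/u_2)$ is H\"older continuous up to the boundary near that point.
\end{lemma}

Let $s$ be the positive root of $s^2-(2-p)s=\frac94(p-1)$, so that $1<s<3/2$, and set
\begin{equation}\label{exp}
k=\frac{s}{s-1},\qquad a=(2-p)(k-1),\qquad \beta=\frac{p-1}2,\qquad\lambda=1+\beta(k-1).
\end{equation}
We have $a>2$ if and only if $s<2-p/2$, that is, $p^2+5p<9$. This holds for $1<p\le7/5$. Thus $2<a<k-1$.

\begin{dfn}
A function on $\R^2$ is polyhomogeneous at $0$, or at infinity, if it has there a complete asymptotic expansion, which may be differentiated termwise, in terms $r^\alpha(\log r)^l\phi(\theta)$. Here $(r,\theta)$ are polar coordinates, $\phi$ is smooth, $\alpha$ is real, and finitely many terms precede any given order. The numbers $\alpha$ are the exponents, and a set of allowed pairs $(\alpha,l)$ is an index set.
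\end{dfn}

\begin{lemma}\label{planar}
There is a $p$-harmonic function $P$ on $\R^2$, homogeneous of degree $k$, with $\nabla P\neq0$ off the origin, which is positive in the sector $|\theta|<\pi/6$ and odd across the lines bounding it. There is $V\in C^\infty(\R^2)$ such that $V(x)+t$ is $p$-harmonic and $V-P$ is polyhomogeneous at infinity with negative exponents.
\end{lemma}
\begin{proof}
For $\epsilon\in\{0,1\}$, the Legendre transform turns $\Delta_p(w(x)+\epsilon t)=0$ into
\begin{equation}\label{hod}
\Psi_{gg}+\mu_\epsilon(g)\big(g^{-1}\Psi_g+g^{-2}\Psi_{\vt\vt}\big)=0,\qquad \mu_\epsilon(g)=\frac{\epsilon+(p-1)g^2}{\epsilon+g^2},
\end{equation}
where $\nabla w=ge^{i\vt}$. Take $\Psi=\Phi(g)\cos\frac{3\vt}2$ with $\vt\in\R/4\pi\mathbb Z$. For $\epsilon=0$ let $\Phi=g^s$. For $\epsilon=1$ let $\Phi$ be a positive multiple of the solution that behaves like $g^{3/2}$ at $0$. The function $y=g\Phi'/\Phi$ satisfies $gy'=y-y^2+\mu_\epsilon(\frac94-y)$, hence stays in $(1,\frac94)$. Therefore
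\[
\det D^2\Psi=-g^{-4}\Phi^2\Big(\mu_\epsilon\big(y-\tfrac94\big)^2\cos^2\tfrac{3\vt}2+\tfrac94(y-1)^2\sin^2\tfrac{3\vt}2\Big)<0 .
\]
The map
\[
x=\nabla\Psi=g^{-1}\Phi\, e^{i\vt}\big(y\cos\tfrac{3\vt}2-\tfrac{3i}2\sin\tfrac{3\vt}2\big)
\]
is thus a local diffeomorphism into $\R^2\setminus\{0\}$. For $\epsilon=1$, infinity is a regular singular point of the equation for $\Phi$, with exponents $s$ and $2-p-s<0$. Since $\Phi$ increases, we can normalize it so that $\Phi-g^s$ has an expansion with negative exponents.

In both cases the map is proper and has winding number $2-3=-1$, so it is a diffeomorphism. The function $w=(y-1)\Phi\cos\frac{3\vt}2$, regarded as a function of $x$, extends to a $C^1$ weak solution across the origin. This defines $P$ for $\epsilon=0$ and $V$ for $\epsilon=1$, and $V$ is smooth because its equation is nondegenerate. The sector $|\vt|<\pi/3$ corresponds to $|\theta|<\pi/6$, and the symmetries of $P$ follow from those of $\Psi$. Inverting $x=\nabla\Psi$ at infinity by successive approximation gives the expansion of $V-P$. Its leading term is that of $-(\Phi-g^s)\cos\frac{3\vt}2$.
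\end{proof}

Let $L_0=\D(DF(\nabla P)\nabla\,\cdot)$ on $\R^2\setminus\{0\}$. Its coefficients are homogeneous of degree $-a$. The degrees of its homogeneous solutions are called indicial roots.

\begin{lemma}\label{kon}
The indicial roots are real and none lies in $(0,a)$. Let $\tilde L$ be a second order operator near $0$ such that $r^{a+2}(\tilde L-L_0)$, written in terms of $r\partial_r$ and $\partial_\theta$, has polyhomogeneous coefficients with positive exponents. If $\tilde Lw$ is polyhomogeneous with exponents $\ge\nu-a-2$, and the $L^2$ averages of $w$ on dyadic annuli are $O(r^\gamma)$, then $w$ is polyhomogeneous. Its leading exponent is either $\ge\nu$ or an indicial root $\ge\gamma$. The bounds are linear in the data. The same holds at infinity, with the signs and inequalities for the exponents reversed.
\end{lemma}
\begin{proof}
Put $A=DF(\nabla P)$. The components of $\nabla P$ are annihilated by $L_0$, so
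\[
L_0(\Psi(\nabla P))=\operatorname{tr}(D^2P\,A\,D^2P\,D^2\Psi).
\]
The $2\times2$ matrix $AD^2P$ is traceless and invertible, so $D^2P\,A\,D^2P$ is a nonzero multiple of $A^{-1}$. Hence $L_0$ is a multiple of the operator in \eqref{hod} with $\epsilon=0$, that is, of
\[
\partial_\tau^2-(2-p)\partial_\tau+(p-1)\partial_\vt^2,\qquad\tau=\log g .
\]
The indicial roots are therefore the numbers $(k-1)\varsigma$ with $\varsigma(\varsigma-2+p)=(p-1)j^2/4$, $j\in\mathbb Z$. This proves the first assertion.

The rest is Kondrat'ev's expansion theorem \cite{Ko}, which here follows from Fourier series in $\vt$. Interior estimates bound the derivatives of $w$. Each term of the right-hand side has a preimage under $L_0$ of the same form, with exponent increased by $a+2$ and possibly one more logarithm. Moving $(\tilde L-L_0)w$ to the right-hand side then improves the remainder by a fixed power of $r$ at each step, at the cost of finitely many homogeneous solutions.
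\end{proof}

\begin{lemma}\label{per}
There are an equilateral triangular lattice $\Gamma\ni0$, with edges parallel to the $x_2$-axis, and a $\Gamma$-periodic function $f$ with the following properties. The function $U=e^{\lambda t}f(x)$ is $p$-harmonic in $\R^3$, and $\nabla U\neq0$ off $\Gamma\times\R$. For some $c_0\in(0,1)$, $f-P$ is polyhomogeneous at $0$ with exponents $>k+c_0$.
\end{lemma}
\begin{proof}
Let $\triangle$ be an equilateral triangle which agrees near $0$ with the sector $|\theta|<\pi/6$. Consider continuous $\phi\ge0$ on $\overline\triangle$ that vanish on $\partial\triangle$ and have all the symmetries of $\triangle$. Let $u$ be the bounded solution in $\triangle\times(-\infty,0)$ with zero lateral data and $u(\cdot,0)=\phi$. It tends to $0$ as $t\to-\infty$, so the comparison principle applies. The operators $S_\tau\phi=u(\cdot,-\tau)$ form an order preserving, homogeneous semigroup, and they are continuous and compact in the sup norm.

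Fix $\tau$ and a compactly supported $\phi_0\not\equiv0$ in our class. Then $S_\tau\phi_0\ge\Lambda_0\phi_0$ with $\Lambda_0>0$. Schauder's theorem, applied to $\phi\mapsto (S_\tau\phi+\ve\phi_0)/\|S_\tau\phi+\ve\phi_0\|$, gives $\|\phi\|=1$ with $\Lambda\phi=S_\tau\phi+\ve\phi_0$. Comparison with the largest multiple of $\phi_0$ below $\phi$ shows that $\Lambda\ge\Lambda_0$. Letting $\ve\to0$, we get a positive solution in $\triangle\times\R$ with $u(x,t+\tau)=e^{\lambda_\tau\tau}u(x,t)$ and $\max u(\cdot,0)=1$. Harnack's inequality bounds $\lambda_\tau$. As $\tau=2^{-i}\to0$, a subsequence converges to a separable solution, whose rate is positive by the maximum principle. After a dilation this rate is $\lambda$. Odd reflection gives $U$, and the symmetry of $f$ makes it $\Gamma$-periodic. We have $U_t\ne0$ inside the prisms, and $\nabla U\neq0$ on their open faces by Hopf's lemma.

By Lemma \ref{ln}, after multiplying $f$ by a constant, $f=P+O(r^{k+\ve})$ for some $\ve\in(0,1)$. The rescalings $r^{-k}U(r\,\cdot)$ converge to $P$ in $C^1$ on annuli, where $\nabla P\ne0$. So Schauder estimates give the corresponding bounds for all derivatives of $f-P$. Now
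\[
\D(G^{p-2}\nabla f)+(p-1)\lambda^2G^{p-2}f=0,\qquad G^2=|\nabla f|^2+\lambda^2f^2 .
\]
Taylor expansion writes $L_0(f-P)$ as a sum of terms that are at least quadratic in $f-P$ or carry an extra factor $r^2$. An expansion of $f$ with remainder $O(r^{k+\gamma})$ thus determines $L_0(f-P)$ up to $O(r^{k+\gamma+\ve/2-a-2})$, and the iteration in Lemma \ref{kon} applies.
\end{proof}

Let $\mathcal C$ be the quotient of $\R^2$ by the shortest vertical vector of $\Gamma$. The lattice points on this cylinder are $z_j=jz_1$, $j\in\mathbb Z$, and we call them vertices. Let $r$ be a $\Gamma$-periodic function, smooth and positive off $\Gamma$, equal to the distance to $\Gamma$ near $\Gamma$. Fix a cut-off $\chi$ with small support, equal to $1$ near $0$. For large $t$ put
\begin{gather*}
\rho=e^{-\beta t},\qquad R=(r^2+\rho^2)^{1/2},\qquad\sigma=\rho/R,\\
Z_j=\frac{x-z_j}\rho,\qquad\chi_j=\chi(x-z_j),\qquad\psi=1-\sum_j\chi(Z_j).
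\end{gather*}
By \eqref{exp},
\begin{equation}\label{scal}
e^{\lambda t}=e^t\rho^{1-k},\qquad e^{(p-1)t}=\rho^{-2}.
\end{equation}

We use functions that are polyhomogeneous on the blow-up of $\mathcal C\times\{\rho\ge0\}$ at the points $(z_j,0)$, see \cite{Me,Gr}. Such a function has three complete expansions, which may be differentiated termwise:
\begin{itemize}
\item an \emph{outer} expansion in terms $\rho^\alpha t^lW(x)$, for $x$ away from $\Gamma$;
\item an \emph{inner} expansion in terms $\rho^\gamma t^lY(Z_j)$, for $Z_j$ bounded;
\item a joint expansion in powers and logarithms of $r$ and $\rho/r$, where both are small.
\end{itemize}

\begin{dfn}
For $b\ge0$, $\A_b$ is the space of such functions on $\mathcal C\times(t_0,\infty)$ whose index sets do not depend on $j$, and for which each of the bounds on coefficients and remainders in the $j$-th period cell is $O(e^{-b'|j|})$ for every $b'<b$. We write $\A=\A_0$. The space $\A^{\alpha,\gamma}$ consists of the elements of $\A$ whose outer exponents are $\ge\alpha$ and whose inner exponents are $\ge\gamma$. A function of $x$ alone is of class $b$ if it is polyhomogeneous at the vertices with the same dependence on $j$.
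\end{dfn}

The following properties are standard, see \cite{Me,Gr}. The last one is the push-forward theorem, see also \cite{GG}.

\begin{enumerate}
\item[(P1)] $\A$ is an algebra and $\A_b$ is an ideal, and both are closed under differentiation. Orders add under multiplication, $\partial_t$ preserves $\A^{\alpha,\gamma}$, and $\nabla_x$ maps it to $\A^{\alpha,\gamma-1}$. Its elements are $O(\sigma^\alpha R^\gamma t^Ce^{\ve|x_1|})$ for every $\ve>0$. Real powers of a periodic element lying between two positive constants belong to $\A^{0,0}$.
\item[(P2)] In $\A^{\alpha,\gamma}$, the outer coefficient of $\rho^{\alpha'}t^l$ has exponents $\ge\gamma-\alpha'$ at the vertices. The inner coefficient of $\rho^{\gamma'}t^l$ has exponents $\le\gamma'-\alpha$ at infinity.
\item[(P3)] If $W$ has exponents $\ge\nu$ at the vertices, then $\rho^\alpha t^l\psi W\in\A^{\alpha,\alpha+\nu}$. If $Y$ is smooth and has exponents $\le\nu$ at infinity, then $\rho^\gamma t^l\chi_jY(Z_j)\in\A^{\gamma-\nu,\gamma}$.
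\item[(P4)] For $E\in\A^{\alpha,\gamma}$, the integral $I_jE=\int\chi_jE\,dx$ has an expansion in terms $\rho^{\gamma'}t^l$ with $\gamma'\ge\min\{\alpha,\gamma+2\}$. The terms with $\gamma'<\alpha$ are obtained by integrating the inner expansion termwise over $\R^2$.
\end{enumerate}
In all these operations, and in Lemma \ref{kon}, the index sets of the result depend only on the index sets of the data.

The next statement is the core of the paper. We let $\Omega_T\subset\R^3$ be the ball of radius $T/2$ centered at $(0,T)$.

\begin{thrm}\label{app}
There is $C_0=C_0(p)$ with the following property. For all $K,\eta>0$ there are smooth functions $v^\pm$ on $\R^2\times(t_0,\infty)$ such that $|v^+-v^-|(0,T)\to2$ as $T\to\infty$ and, for all large $T$,
\begin{align}
&|\nabla v^\pm|\ge1,\quad |v^\pm|+|\nabla v^\pm|+|\nabla^2v^\pm|\le e^{C_0T}&&\text{in }\Omega_T,\label{a1}\\
&|\Delta_pv^\pm|\le e^{-KT}&&\text{in }\Omega_T,\label{a2}\\
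&|v^+-v^-|\le e^{-KT}&&\text{in }\Omega_T\cap\{|x_1|\ge\eta T\}.\label{a3}
\end{align}
\end{thrm}

\section{Proof of the main results}\label{s:main}

We begin with Theorem \ref{app}.

\begin{proof}[Proof of Theorem \ref{app}]
Fix $0<c<\min\{c_0,(a-2)/6\}$ and $\nu=a/2+2c$. Then
\begin{equation}\label{nu}
[\nu-c,\nu]\subset(a/2,a),\qquad 1+c\le\nu\le a-1-c .
\end{equation}
For $m\in\R$ put $m^*=m+1-\nu$, so that $m^*+c\le m$ and $m^*+a-2\ge m+c$. Corrections and errors are measured in the spaces
\begin{align*}
\W^m&=\{w\in\A:\ e^{-t}\nabla w\in\A^{m^*,m}\},\\
\E^m&=\{E\in\A^{m^*+a-2,\,m-3}:\ \text{no $I_jE$ has an exponent below $m$}\}.
\end{align*}
From the identity
\begin{equation}\label{flux}
I_j\D\mathbf G=\partial_t I_j\mathbf G^t-\int\mathbf G^x\cdot\nabla\chi_j\,dx
\end{equation}
and (P4) we obtain
\begin{equation}\label{div}
\mathbf G\in\A^{m^*+a-2,\,m-2}\quad\Longrightarrow\quad\D\mathbf G\in\E^m .
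\end{equation}
The proof has six steps.

\medskip
\emph{Step 1: The first approximation.} We replace each critical line of $U$ by a thin nondegenerate core of radius $\rho$. Set
\[
v_0=e^t\Big[1+\sum_j\chi_j\,\rho V(Z_j)+\rho^{1-k}\psi\Big(f-\sum_j\chi_jP(x-z_j)\Big)\Big].
\]
This is a $\Gamma$-periodic element of $\A$. In the cell of $z_0=0$, with $Z=Z_0$,
\[
e^{-t}(v_0-U)=1+\chi_0\,\rho\,(V-P)(Z)-\chi(Z)\rho^{1-k}(f-P).
\]
Lemmas \ref{planar} and \ref{per} give
\begin{gather}
|\nabla(v_0-U)|\le Ce^t,\qquad\partial_t(v_0-U)=e^t(1+O(\rho)),\label{out}\\
e^{-t}\nabla v_0=(\nabla V(Z),1)+O(\sigma^{1-k}R^{c_0})\quad\text{on }\operatorname{supp}\chi_0 .\label{inn}
\end{gather}
For large $t$ at least one of $R$, $\sigma$ is small, so $|\nabla v_0|$ is comparable to $e^t\sigma^{1-k}$. By (P1),
\[
D^iF(\nabla v_0)\in e^{(p-1-i)t}\A^{a+(i-1)(k-1),\,0}.
\]
Since $k>\nu$, it follows from \eqref{scal} and \eqref{div} that for $i\ge1$
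\begin{equation}\label{mult}
w_l\in\W^{m_l}\quad\Longrightarrow\quad\D\big(D^iF(\nabla v_0)[\nabla w_1,\dots,\nabla w_i]\big)\in\E^{m_1+\dots+m_i}.
\end{equation}
In particular $L=\D(DF(\nabla v_0)\nabla\,\cdot)$ maps $\W^m$ to $\E^m$.

\emph{Claim: $\Delta_pv_0\in\E^c$.} We have $\Delta_pv_0=\D\mathbf G$ with $\mathbf G=F(\nabla v_0)-F(\nabla U)$. By \eqref{out}, $\mathbf G=O(\rho^{a-2})$ away from $\Gamma$. So the outer exponents of $\Delta_pv_0$ are at least $a-2\ge c^*+a-2$. By \eqref{inn} and the equation for $V$, its inner exponents are at least $c_0-3$.

It remains to examine $I_0\Delta_pv_0$. Write
\[
\mathbf G^t=|\nabla v_0|^{p-2}\partial_t(v_0-U)+\big(|\nabla v_0|^{p-2}-|\nabla U|^{p-2}\big)U_t .
\]
We have $|U_t|\le Cr|\nabla U|$, and $|q'|\,\big||q|^{p-2}-|q'|^{p-2}\big|\le2|q|^{p-2}|q-q'|$. Together with \eqref{out} and \eqref{inn}, this gives
\[
\mathbf G^t=\rho^{-2}\big(1+|\nabla V(Z)|^2\big)^{(p-2)/2}+O(\rho^{-2}\sigma^aR^{c_0}).
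\]
Because $a>2$, we conclude that $I_0\mathbf G^t=\text{const}+O(\rho^c)$. By \eqref{flux}, a primitive of $I_0\Delta_pv_0$ has the same form. Hence $I_0\Delta_pv_0$ has no exponent below $c$, and the claim is proved. This is where \eqref{scal} is needed: the current carried by each core is constant in $t$ to leading order.

\medskip
\emph{Step 2: The outer problem.} Let $L_U=\D(DF(\nabla U)\nabla\,\cdot)$ and $\lambda'=(2-p)\lambda$.

\emph{Claim:} Let $a/2<\nu'<a$, $\omega\in\R$ and $l\ge0$. For $G$ of class $0$ with exponents $\ge\nu'-a-2$, the equation
\begin{equation}\label{oeq}
L_Uw=e^{(\omega-\lambda')t}t^lG(x)\qquad\text{off }\Gamma\times\R
\end{equation}
has a solution $w=e^{\omega t}\sum_{i\le l'}t^iW_i(x)$, linear in $G$, with $W_i$ of class $0$ and with exponents $\ge\nu'$. Here $l'$ does not depend on $G$. Given $b>0$, there are finitely many linear conditions on a function $G$ of class $b$ which ensure that the $W_i$ are of class $b$.

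We have $L_U(e^{\omega t}W)=e^{(\omega-\lambda')t}L(\omega)W$, where
\[
\langle L(\omega)W,\varphi\rangle=-\int A_U(\nabla W,\omega W)\cdot\big(\nabla\varphi,(\lambda'-\omega)\varphi\big)\,dx,\qquad A_U=DF(\nabla f,\lambda f).
\]
The eigenvalues of $A_U$ are comparable to $r^{-a}$. For $\zeta\in\mathbb C\setminus\{0\}$, let $H_\zeta$ be the space of functions on $\mathcal C$ with $W(x+z_1)=\zeta W(x)$ and
\[
\int_{\rm cell}r^{-a}\big(|\nabla W|^2+r^{-2}|W|^2\big)<\infty .
\]
Let $L(\omega,\zeta):H_\zeta\to H_{1/\zeta}^*$ be the induced operator. By Hardy's inequality, $-L(\lambda'/2,1)$ is coercive, and $H_1$ embeds compactly in $L^2(r^{-a}dx)$. Identifying $H_\zeta$ with $H_1$ by an exponential factor in $x_1$, we see that $L(\omega,\zeta)$ is a holomorphic family of compact perturbations of $L(\lambda'/2,1)$. Near each point, a Schur complement gives
\[
L(\omega',\zeta)^{-1}=K_0+K_1Q^{-1}K_2 ,
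\]
where all factors depend holomorphically on $(\omega',\zeta)$, $Q$ is a finite square matrix, and $\det Q\not\equiv0$.

Consequently, for generic $\zeta$ the inverse has a Laurent expansion at $\omega'=\omega$ with a pole of fixed finite order, possibly zero. Its coefficients are meromorphic in $\zeta$, with principal parts of finite rank. The operator
\[
\mathcal K(\zeta)=\operatorname*{Res}_{\omega'=\omega}\ l!\,(\omega'-\omega)^{-l-1}e^{\omega't}L(\omega',\zeta)^{-1}
\]
has the same properties, and it solves \eqref{oeq} for $G\in H^*_{1/\zeta}$.

Now let $G$ be of class $0$. Since $\nu'>a/2$, it lies locally in the dual space. Split $G=G_++G_-$ by a cut-off that is constant near the vertices, with $G_\pm$ supported in $\{\pm x_1>-C\}$. Put
\[
\widehat G_\pm(\zeta)=\sum_j\zeta^{-j}G_\pm(\cdot+jz_1),\qquad
w=\operatorname{Re}\sum_\pm\frac1{2\pi i}\oint_{|\zeta|=e^{\pm\ve}}\mathcal K(\zeta)\widehat G_\pm(\zeta)\,\frac{d\zeta}\zeta .
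\]
The series converge on these contours, and $w$ solves \eqref{oeq}. It does not depend on small $\ve>0$, so the energy norms of the $W_i$ in the $j$-th cell are $O(e^{\ve|j|})$ for every $\ve$.

If $G$ is of class $b$, then $\widehat G_\pm$ are holomorphic in $e^{-b}<|\zeta|<e^b$. The requirement that $\mathcal K\widehat G_\pm$ have no poles there consists of finitely many linear conditions. Under these conditions we can shift the contours, and the norms are $O(e^{-b'|j|})$ for every $b'<b$.

Finally, the energy bound says that $W_i=O(r^{a/2})$ in the mean on dyadic annuli. The $W_i$ solve a triangular system, with $L(\omega)$ on the diagonal and lower order terms elsewhere. Lemma \ref{kon} shows that they are polyhomogeneous, with the same dependence on $j$. Their exponents are $\ge\nu'$ because there is no indicial root in $[a/2,\nu')$. This proves the claim.

\medskip
\emph{Step 3: The inner problem.} Let $A_V=DF(\nabla V,1)$. Its eigenvalues are comparable to $(1+|Z|)^{-a}$. Let $L_VY=\D_Z\big(A_V(\nabla Y,0)\big)^x$.

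\emph{Claim:} Let $0<\nu'<a$. If $G\in C^\infty(\R^2)$ has exponents $\le\nu'-a-2$ at infinity and $\int G=0$, then $L_VY=G$ has a smooth solution with exponents $\le\nu'$. It depends linearly and boundedly on $G$.

Solving term by term at infinity, we find $Y_0$ with exponents $\le\nu'$ such that $G-L_VY_0=O(|Z|^{-a-2})$. The flux of $Y_0$ through large circles tends to zero since $\nu'<a$. So $G-L_VY_0$ still has integral zero. Hardy's inequality gives
\[
\int(1+|Z|)^{-a-2}Y^2\le C\int(1+|Z|)^{-a}|\nabla Y|^2\qquad\text{if }\int_{B_1}Y=0 .
\]
The Lax--Milgram lemma therefore solves the remaining equation, with a solution that is $O(|Z|^{a/2})$ in the mean. Lemma \ref{kon} finishes the proof of the claim, since every indicial root below $a$ is $\le0$.

We apply the claim with $\nu'=1$ to get $Y_*$, with exponents $\le1$, such that
\begin{equation}\label{cell}
\D_Z\big(A_V(\nabla Y_*,1)\big)^x=0 .
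\end{equation}
Testing \eqref{cell} with $Y_*$, which is allowed because $a>2$, we find
\begin{equation}\label{kap}
\kappa:=\int\big(A_V(\nabla Y_*,1)\big)^t\,dZ=\int A_V(\nabla Y_*,1)\cdot(\nabla Y_*,1)\,dZ\in(0,\infty).
\end{equation}
This number is the conductance of a core.

\medskip
\emph{Step 4: Improving the error.}

\emph{Claim:} Let $b>0$, and let $\mathcal S$ be the space of all $E\in\E^m$ with given index sets. There is a linear map $\mathcal G:\mathcal S\to\W^m$, whose values have fixed index sets, such that
\begin{equation}\label{imp}
e^{-t}\mathcal GE\in\A^{m^*,m},\qquad E-L\mathcal GE\in\E^{m+c}.
\end{equation}
Moreover, there is a linear map $\Lambda:\mathcal S\to\R^N$, with $N$ finite, such that
\begin{equation}\label{dec}
E\in\A_b,\quad\Lambda E=0\quad\Longrightarrow\quad\mathcal GE\in\A_b .
\end{equation}

We make three corrections. After each one we replace $E$ by the new error, which stays in $\E^m$ by \eqref{mult}.

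(a) Consider the finitely many outer terms $\rho^{\alpha+a-2}t^lG(x)$ of $E$ with $m^*\le\alpha<m^*+c$. By (P2), $G$ has exponents $\ge\nu'-a-2$, where $\nu'=m+1-\alpha\in(\nu-c,\nu]$. Solve \eqref{oeq} with $\omega=1-\beta\alpha$, for which $e^{(\omega-\lambda')t}=\rho^{\alpha+a-2}$, and multiply the solution by $\psi$. By (P3) the result lies in $e^t\A^{\alpha,m+1}\subset\W^m$. By \eqref{out}, away from $\Gamma$ the coefficients of $L$ and $L_U$ agree up to a relative error $O(\rho^{k-1})$. So after these corrections the outer exponents of $E$ are at least $m^*+c+a-2$.

(b) At each vertex, consider the inner terms $\rho^{\gamma-3}t^lG(Z_j)$ of $E$ with $m\le\gamma<m+c$. By (P2), $G$ has exponents $\le\nu'-a-2$, where $\nu'=\nu-c+\gamma-m\in[\nu-c,\nu)$. By (P4), $\int G$ is the coefficient of $\rho^{\gamma-1}t^l$ in $I_jE$. It vanishes because $\gamma-1<m$. Solve $L_VY=G$ by Step 3 and use the correction $e^t\rho^{\gamma+1}t^l\chi_jY(Z_j)$, which lies in $e^t\A^{m^*+c,\gamma+1}$. By \eqref{inn}, its image under $L$ is $\rho^{\gamma-3}t^l(G+O(\rho^{c_0}))$ for bounded $Z_j$. After these corrections,
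\begin{equation}\label{ab}
E\in\A^{m^*+c+a-2,\,m+c-3}.
\end{equation}

(c) Let $\iota_j(t)$ be the sum of the terms of $I_jE$ with exponents in $[m,m+c)$. Choose $h_j(t)$, linear in $\iota_j$, with
\[
\kappa\,(e^{-t}h_j')'=\iota_j ,
\]
and such that $e^{-t}h_j$ is a finite sum of terms $\rho^\gamma t^l$ with the same exponents. Use the correction
\[
w=\sum_j\chi_j\big(h_j+\rho h_j'\,Y_*(Z_j)\big).
\]
Both $e^{-t}w$ and $e^{-t}\nabla w$ lie in $\A^{m,m}$, so $\mathbf G=DF(\nabla v_0)\nabla w\in\A^{m+a-2,m-2}$. By \eqref{inn}, the inner terms of $\mathbf G$ with exponents below $m+c-2$ add up to
\[
e^{(p-2)t}h_j'\,A_V(\nabla Y_*,1).
\]
By \eqref{cell} and $m\ge m^*+c$, the function $Lw=\D\mathbf G$ lies in the space \eqref{ab}. By (P4), \eqref{scal} and \eqref{kap}, we have $I_j\mathbf G^t=\kappa e^{-t}h_j'$ up to terms with exponents $\ge m+c$. Then \eqref{flux} gives $I_jLw=\iota_j$ up to such terms. The new error therefore lies in $\E^{m+c}$.

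Let $\mathcal GE$ be the sum of all these corrections. Then \eqref{imp} holds. Corrections (b) and (c) are made vertex by vertex with uniform bounds, so they preserve $\A_b$. By Step 2, correction (a) preserves $\A_b$ under finitely many linear conditions on $E\in\mathcal S\cap\A_b$. Extending these functionals linearly to $\mathcal S$ gives $\Lambda$, and the claim follows.

\medskip
\emph{Step 5: The nonlinear iteration.} Fix integers $J,\bar m$ and a number $b$, all to be chosen large. Replace $\Delta_p(v_0+w)$ by its Taylor polynomial
\[
\N(w)=\sum_{i=0}^J\frac1{i!}\D\big(D^iF(\nabla v_0)[\nabla w,\dots,\nabla w]\big).
\]
If $w\in\W^c$ and $w'\in\W^m$ with $m\ge c$, then by \eqref{mult}
\begin{equation}\label{newton}
\N(w+w')-\N(w)-Lw'\in\E^{m+c}.
\end{equation}
Hence, if $\N(w)\in\E^m$, the update $w\mapsto w-\mathcal G\N(w)$ puts $\N(w)$ in $\E^{m+c}$.

Let $m_1=1/\beta+\nu-1$. We start from $w=0$, for which $\N(0)\in\E^c$ by Step 1. Finitely many updates give $\bar w\in\W^c$ with $\N(\bar w)\in\E^{m_1}$.

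We now prescribe the potentials of $D$ cores. For $\xi\in\R^D$ let
\[
w_0(\xi)=\bar w+\sum_{j=1}^D\xi_j\chi_j .
\]
The sum has zero gradient near the vertices, and $e^{-t}=\rho^{1/\beta}=\rho^{m_1^*}$. So the sum lies in $\W^{m_1}$, and $\N(w_0(\xi))\in\E^{m_1}$. Continue with
\[
w_{i+1}(\xi)=w_i(\xi)-\mathcal G_i\N(w_i(\xi)),\qquad 0\le i<\bar\imath,
\]
where $\mathcal G_i$ and $\Lambda_i$ are given by Step 4 with $m=m_1+ic$, and $m_1+\bar\imath c\ge\bar m$.

The index sets that occur do not depend on $\xi$ or on $D$. The maps $\mathcal G_i$ and $\Lambda_i$ can therefore be fixed before $D$ is chosen. Let $N_*$ be the total number of components of the $\Lambda_i$, and take $D>N_*$. Each $w_i(\xi)$ is a polynomial in $\xi$ with coefficients in $\A$, so
\[
\xi\longmapsto\big(\Lambda_i\N(w_i(\xi))\big)_{0\le i<\bar\imath}\in\R^{N_*}
\]
is continuous. By the Borsuk--Ulam theorem it takes the same value at two points $\pm\xi$ with $\max_j|\xi_j|=1$.

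For this $\xi$ we claim that $w_i(\xi)-w_i(-\xi)\in\A_b$ for all $i\le\bar\imath$. For $i=0$ the difference is supported in finitely many cells. If the claim holds for $i$, then $\N(w_i(\xi))-\N(w_i(-\xi))\in\A_b$, because $\A_b$ is an ideal. This difference is annihilated by $\Lambda_i$, so \eqref{dec} gives the claim for $i+1$.

Put $w^\pm=w_{\bar\imath}(\pm\xi)$. We have shown that
\begin{equation}\label{fin}
e^{-t}w^\pm,\ e^{-t}\nabla w^\pm\in\A^{c^*,c},\qquad\N(w^\pm)\in\E^{\bar m},\qquad w^+-w^-\in\A_b .
\end{equation}
At a vertex, the corrections added to $w_0(\pm\xi)$ are $O(e^t\rho^{m_1}t^C)=O(\rho^{\nu-1}t^C)$ by \eqref{imp}. Hence $(w^+-w^-)(z_j,t)\to2\xi_j$. After a lattice translation, a vertex with $|\xi_j|=1$ is at the origin.

\medskip
\emph{Step 6: Conclusion.} Let $v^\pm=v_0+w^\pm$, lifted to $\R^2\times(t_0,\infty)$. In $\Omega_T$ we have $e^{-3\beta T/2}\le\rho\le e^{-\beta T/2}$, and the factors $t^Ce^{\ve|x_1|}$ in (P1) amount to $e^{o(T)}$. By \eqref{fin} and $\nu<k$,
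\[
|\nabla w^\pm|\le e^{o(T)}e^t\rho^c\sigma^{1-\nu}\le e^{o(T)}\rho^c|\nabla v_0| .
\]
Each further derivative costs at most a factor $\rho^{-1}$. This gives \eqref{a1} with $C_0$ independent of $J$, $\bar m$ and $b$. Taylor's formula and \eqref{fin} also give
\[
|\Delta_pv^\pm|\le e^{CT}\big(\rho^{cJ}+\rho^{\bar m}\big)\quad\text{in }\Omega_T
\]
for large $T$, with $C=C(p)$. So \eqref{a2} holds if $J$ and $\bar m$ are large. Finally, $w^+-w^-\in\A_b$ gives $|v^+-v^-|\le e^{CT}e^{-b|j|/2}$ in the part of $\Omega_T$ above the $j$-th cell. For $b$ large this is \eqref{a3}.
\end{proof}

It remains to pass from approximate to exact solutions.

\begin{proof}[Proof of Theorem \ref{main}]
Take $v^\pm$ from Theorem \ref{app}, with $\eta/12$ in place of $\eta$ and with $K$ to be chosen. Below, $C,\theta>0$ depend only on $p$ and $d$, and $T$ is large.

Let $u^\pm$ be $p$-harmonic in $\Omega_T$ with the boundary values of $v^\pm$. Then $|u^\pm|\le e^{C_0T}$ and $\|\nabla u^\pm\|_p\le\|\nabla v^\pm\|_p$. We drop the signs for a moment. The monotonicity of $F$, H\"older's inequality, \eqref{a1} and \eqref{a2} give
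\begin{align*}
\|\nabla(u-v)\|_p^2&\le C\big\||\nabla u|+|\nabla v|\big\|_p^{2-p}\int_{\Omega_T}\big(F(\nabla u)-F(\nabla v)\big)\cdot\nabla(u-v)\\
&\le e^{CT}\int_{\Omega_T}|\Delta_pv|\,|u-v|\le e^{(C-K)T}.
\end{align*}
Rescale $\Omega_T$ to $B_3$ by $X\mapsto(0,T)+TX/6$, keeping the names of the functions. The interior estimate and \eqref{a1} bound $u^\pm$ and $v^\pm$ in $C^{1,\alpha}(B_{5/2})$ by $e^{CT}$. By Poincar\'e's inequality and interpolation,
\begin{equation}\label{close}
\|u^\pm-v^\pm\|_{C^1(B_{5/2})}\le e^{(C-\theta K)T}.
\end{equation}

For $K$ large it follows that $|\nabla u^\pm|\ge1/2$ in $B_{5/2}$. So $u^\pm$ are real analytic there. They solve the uniformly elliptic equation
\[
\Delta u+(p-2)|\nabla u|^{-2}\,D^2u\,\nabla u\cdot\nabla u=0,
\]
whose coefficients have H\"older norm at most $e^{CT}$. Schauder estimates depend polynomially on this norm. Hence there is $C_*=C_*(p,d)$, independent of $K$, such that
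\[
\|u^\pm\|_{C^{d+1}(B_{9/4})}\le e^{C_*T}.
\]

By Theorem \ref{app} and \eqref{close}, we have $|u^+(0)-u^-(0)|\ge1$, while $|u^+-u^-|\le e^{(C-\theta K)T}$ on $B_{9/4}\cap\{|X_1|\ge\eta/2\}$. Interpolating with the $C^{d+1}$ bound and decreasing $\theta$, we get
\[
\|u^+-u^-\|_{C^d(B_2\cap\{|X_1|\ge\eta\})}\le e^{(C-\theta K)T}.
\]
Choose $K$ so that also $\theta K-C\ge MC_*$. Then $\delta=e^{-C_*T}$, $u=\delta u^+$ and $v=\delta u^-$ have all the required properties. Every sufficiently small $\delta$ arises in this way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For i), rescale so that $r_3=1$. Center the balls at $\ell e_1$ with $r_1<\ell<r_2$, and take $\eta=\ell-r_1$. The largest ball lies in $B_2$, the smallest lies in $\{X_1\ge\eta\}$, and the middle one contains the origin. For the functions of Theorem \ref{main}, inequality \eqref{tb} would give $\delta\le C\delta^{M\theta}$ for all small $\delta$. This is false when $M\theta>1$.

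Statement ii) follows in the same way, since the Cauchy data of $u$ and $v$ on $\partial B_1\cap\{|X_1|\ge\eta\}$ differ by $O(\delta^M)$.
\end{proof}

\end{document}
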